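\documentclass[a4paper,11pt,reqno]{article}
\usepackage[hmargin=3cm,vmargin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ao}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\tr}{{\rm Tr}\,}
\newcommand{\1}{\mathds{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\jp}[1]{\langle #1\rangle}

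\title{The free energy of dilute Bose gases\\ with partly attractive interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a Bose gas in the thermodynamic limit, with a superstable pair potential that may have a hard core and an attractive part. We prove the Lee--Huang--Yang formula for the free energy at low temperatures, for every coupling strictly below the threshold of many-body binding. It follows from a comparison theorem that holds through the critical temperature: if two such potentials decay like $|x|^{-5}$ or faster and have the same scattering length, then for $T\lesssim\rho^{2/3}$ their free energy densities differ by $O(\rho^{1-\eps}(\rho^2+T^{5/2}))$.
\end{abstract}

\section{Introduction}

At low density, the thermodynamics of a Bose gas should depend on the interaction only through its scattering length $\ao$. The best known instance is due to Lee, Huang and Yang \cite{LHY}, who computed the ground state energy and the excitation spectrum at density $\rho$. Their results suggest that the free energy per unit volume at temperatures $T\sim\rho\ao$ is close to
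\begin{equation}\label{eq:LHY}
f_{\rm LHY}(\rho,T)=4\pi\ao\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho\ao^3}\Big)+\frac{T}{(2\pi)^3}\int_{\R^3}\log\Big(1-e^{-\sqrt{p^4+16\pi\rho\ao p^2}/T}\Big)\dd p .
\end{equation}

For repulsive potentials this is now well understood. At $T=0$ the leading term was obtained by Dyson \cite{Dyson} and Lieb--Yngvason \cite{LY}, and the second by Yau--Yin \cite{YY} and Fournais--Solovej \cite{FS,FS2}; the upper bound for hard cores is recent \cite{BBCOS}. At positive temperature, Haberberger, Hainzl, Nam, Seiringer and Triay \cite{HHNST} proved that \eqref{eq:LHY} is a lower bound for integrable, non-negative, radially decreasing potentials of compact support. Hard cores were included in \cite{FJGMOT}, and a matching upper bound for square integrable potentials was given in \cite{HHST}. At temperatures comparable to the critical one, $T\sim\rho^{2/3}$, the first correction to the ideal gas is due to Seiringer \cite{Sei08} and Yin \cite{Yin10}. The next correction was obtained as an upper bound in \cite{BOS}.

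Real atoms, however, attract each other at large distances. Lieb and Yngvason \cite{LY} conjectured that the positivity of the potential can be replaced by the absence of many-body bound states. The lower bounds in the literature concern the leading order of the ground state energy, and they require the negative part to be shallow or narrow \cite{Lee,YinNeg}; see \cite{RT} for a recent account. Positivity enters the proofs of \cite{HHNST,FJGMOT} at their first step, where the interaction between different boxes is dropped, and it is used repeatedly afterwards.

In this paper we remove the sign condition from the theorem of \cite{HHNST}. We do so by showing that the free energy is universal, with an error far below the Lee--Huang--Yang order, from zero temperature up to and beyond the critical one.

\subsection{Main result}

Let $V:\R^3\to\R\cup\{+\infty\}$ be even and measurable, and consider
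\begin{equation}\label{eq:HN}
H_N=\cK+\cU[V],\qquad \cK=\sum_{i=1}^N-\Delta_{x_i},\qquad \cU[V]=\sum_{1\le i<j\le N}V(x_i-x_j).
\end{equation}
Fix $4<\sigma\le5$. We call $V$ \emph{admissible} if it has the following properties.
\begin{itemize}
\item[(A1)] \emph{Decay.} $|V(x)|\le C|x|^{-\sigma}$ for large $|x|$.
\item[(A2)] \emph{Superstability.} There are $M,c,B>0$ such that for all $N$
$$\cU[\min\{V,M\}]\ge c\,\#\{i<j:|x_i-x_j|\le1\}-BN .$$
\item[(A3)] \emph{No binding.} The critical coupling
$$\lambda_*(V)=\sup\{\lambda\ge0:\ \cK+\lambda\,\cU[V]\ge0\text{ on }L^2(\R^{3N})\text{ for all }N\}$$
is larger than $1$.
\end{itemize}
The scattering length $\ao=\ao(V)$ is defined by
\begin{equation}\label{eq:a}
8\pi\ao=\inf\Big\{\int_{\R^3}\big(2|\nabla\varphi|^2+V\varphi^2\big):\ 1-\varphi\in\dot H^1(\R^3)\Big\}.
\end{equation}
We realize $H_N$ on $L^2_s(\Lambda^N)$, $\Lambda=(-L/2,L/2)^3$, with Dirichlet boundary conditions. Under (A1) and (A2) the free energy density
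$$f_V(\rho,T)=\lim_{L\to\infty,\ N/L^3\to\rho}-\frac{T}{L^3}\log\tr e^{-H_N/T}$$
exists for small $\rho$, and the canonical and grand canonical ensembles are equivalent \cite[Section 3.5]{Ruelle}. At $T=0$ it is the ground state energy density.

\begin{theorem}\label{thm:main}
Let $V$ be admissible. Then $\ao>0$. Let $\nu=1/5000$ and $\nu'=\min\{\nu,(\sigma-4)/4\}$. If $\rho\ao^3$ is small enough and $0\le T\le\rho\ao(\rho\ao^3)^{-\nu}$, then
\begin{equation}\label{eq:lower}
f_V(\rho,T)\ge f_{\rm LHY}(\rho,T)-C(\rho\ao)^{5/2}(\rho\ao^3)^{\nu'} .
\end{equation}
Moreover, for every $C_0>0$ there is $\eps>0$ such that for $0\le T\le C_0\rho\ao$
\begin{equation}\label{eq:upper}
f_V(\rho,T)\le f_{\rm LHY}(\rho,T)+C(\rho\ao)^{5/2}(\rho\ao^3)^{\eps}.
\end{equation}
The constants depend only on $V$ and, in \eqref{eq:upper}, on $C_0$.
\end{theorem}

Theorem \ref{thm:main} is deduced from the results of \cite{HHNST,HHST}, applied to a single smooth repulsive potential, and from the following theorem. Its proof takes up most of the paper.

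\begin{theorem}[Universality of the free energy]\label{thm:univ}
Let $V$ and $W$ be admissible with $\ao(V)=\ao(W)$, and let $\kappa<(\sigma-1)/2$. There are $c,C>0$ such that for all $0<\rho\le c$ and $0\le T\le c$
\begin{equation}\label{eq:univ}
|f_V(\rho,T)-f_W(\rho,T)|\le C\,(\rho+T^{3/2})\,(\rho+T^{5/4})^{\kappa}.
\end{equation}
\end{theorem}

For $\sigma=5$ every $\kappa<2$ is allowed. This exponent cannot be raised, even for very regular potentials.

\begin{proposition}\label{prop:sharp}
Let $V,W\ge0$ be admissible, bounded, radial and compactly supported, with equal scattering lengths and different effective ranges. For every $\eps>0$ there is $c>0$ such that for small $T$
$$\sup_{0<\rho\le T^{3/2}}|f_V(\rho,T)-f_W(\rho,T)|\ge c\,T^{4+\eps}.$$
In particular, \eqref{eq:univ} fails for every $\kappa>2$.
\end{proposition}

Let us comment on these results.

\begin{itemize}
\item[{\bf 1.}] The potentials of \cite{HHNST} are admissible with $\sigma=5$, and so are hard spheres. For them $\nu'=\nu$. Condition (A2) also holds if $V$ is bounded below, satisfies (A1), and $|x|^3V(x)\to+\infty$ at the origin \cite[Section 3.2]{Ruelle}. An example is the Lennard--Jones potential. We show in Lemma \ref{lem:coercive} that (A1) and (A2) imply $\lambda_*(V)>0$, so the theorems apply to $\lambda V$ in the whole range $0<\lambda<\lambda_*(V)$.

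\item[{\bf 2.}] Condition (A3) cannot be dropped. If $\lambda_*<1$, widely separated bound clusters give $f_V\le-c\rho$. The formula can also fail for $\lambda_*=1$. Take $V=+\infty$ for $|x|<9/10$ and for $1<|x|<2$, $V=-v$ in between, and $V=0$ for $|x|\ge2$. Then $\ao=2$, and the particles form permanent clusters of bounded size which repel each other. At the largest $v$ for which all $H_N$ are non-negative, a cluster of some size $k\ge2$ has zero internal energy. Treating such clusters as hard spheres of diameter $4$ and relative mass $k$, Dyson's bound gives $f_V(\rho,0)\le16\pi k^{-3}\rho^2(1+o(1))$, which is less than $4\pi\ao\rho^2$.

\item[{\bf 3.}] Let $\sigma=5$ and $T\le C\rho^{2/3}$. Then \eqref{eq:univ} is $O(\rho^{8/3-\eps})$, which is smaller than the Lee--Huang--Yang term throughout the condensed phase. So the known results near the critical temperature carry over to all admissible potentials, hard cores included. Let $f_0$ and $\rho_0$ be the free energy and the condensate density of the ideal gas. By \cite{Sei08,Yin10},
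$$f_V=f_0+4\pi\ao(2\rho^2-\rho_0^2)+o(\rho^2)$$
as $\rho\to0$ with $T\rho^{-2/3}$ fixed. By \cite[Theorem 1]{BOS}, if $\rho_0>0$, then for every $\eps>0$
$$f_V\le f_0+4\pi\ao(2\rho^2-\rho_0^2)-\tfrac{16\sqrt\pi}{3}\,T(\ao\rho_0)^{3/2}+C\rho^{7/3-\eps}.$$

\item[{\bf 4.}] We do not enlarge the temperature ranges in Theorem \ref{thm:main}, which are those of \cite{HHNST,HHST}. Theorem \ref{thm:univ} reduces that question to one repulsive potential. We also leave open the endpoint $\kappa=2$ and tails with $3<\sigma\le4$.
\end{itemize}

\subsection{Outline of the proof}

{\bf General ideas.} We join $V$ to $W$ by a path of potentials $V_\tau$ with constant scattering length. Let $\bar\rho_2$ be the pair correlation function of the Gibbs state and $\varphi$ the scattering solution. Then
$$\frac{\rm d}{{\rm d}\tau}f_{V_\tau}=\frac12\int\dot V_\tau\,\bar\rho_2,\qquad 0=8\pi\frac{\rm d}{{\rm d}\tau}\ao(V_\tau)=\int\dot V_\tau\,\varphi^2 .$$
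It therefore suffices to show that $\bar\rho_2\approx\cC\varphi^2$ at short distances, for some number $\cC$. This factorization and its link to the free energy are well known in physics, where $\cC$ is essentially Tan's contact \cite{Tan,Cherny}. Our task is to prove it for the exact Gibbs state with a quantitative error. We need neither the value of $\cC$ nor condensation. This is why the argument passes through the critical temperature.

\medskip\noindent
{\bf Local particle numbers.} The relevant length is $\ell\sim(\rho+T^{5/4})^{-1/2}$. We compare the Gibbs state with the state obtained by emptying a ball of radius $\ell$. This shows that a local external potential of Hardy type changes the total free energy by only $O(1/\ell)$. From this we obtain exponential moments of local particle numbers.

\medskip\noindent
{\bf Correlation functions.} The energy--entropy inequality \cite{FV} shows that the $k$-particle density matrix is a subsolution of the $k$-body heat equation. The source consists of the $(k+1)$-particle density matrix and a thermal term. A bootstrap on this hierarchy bounds all correlation functions. Unlike the superstability estimates of \cite{Ruelle70,Park}, these bounds keep track of the powers of the density.

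\medskip\noindent
{\bf The pair correlation.} Since triples are rare, the two-particle density matrix almost solves the zero-energy scattering equation. A regularity estimate for that equation gives the factorization. All bounds are uniform in $\sup V$, which allows us to reach hard cores.

\medskip\noindent
{\bf Organization of the proof.} Section \ref{sec:prelim} contains the consequences of admissibility and the few-body estimates. The three steps above are carried out in Sections \ref{sec:local}, \ref{sec:corr} and \ref{sec:pair}. We prove Theorem \ref{thm:univ} in Section \ref{sec:univ}, and Theorem \ref{thm:main} and Proposition \ref{prop:sharp} in Section \ref{sec:final}.

\medskip\noindent
{\bf Notation.} We write $\jp x=(1+|x|^2)^{1/2}$ and $w(x)=\jp x^{-\sigma}$. The ball of radius $r$ around $z$ is $B_r(z)$, and $B_r=B_r(0)$. Capital letters $X,Y$ denote points of $\R^{3k}$. Operator inequalities are meant in the sense of quadratic forms.

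\section{Preliminaries}\label{sec:prelim}

\subsection{Coercivity}

The infimum of the spectrum of an operator of the form \eqref{eq:HN} is the same with and without Bose symmetry. We use this without further mention. The first lemma is a rough version of the bound in \cite{LY}.

\begin{lemma}\label{lem:box}
Let $r\ge1$. For $N$ particles in a cube of side $r$ with Neumann boundary conditions,
\begin{equation}\label{eq:box}
\cK+\cU[\1_{B_1}]\ge c\,r^{-3}N(N-1).
\end{equation}
On $\R^{3N}$ we have
\begin{equation}\label{eq:tail}
\cU\big[w\min\{1,|\cdot|/r\}\big]\le Cr^{-1}\big(\cK+\cU[\1_{B_1}]\big).
\end{equation}
\end{lemma}

\begin{proof}
By the Poincar\'e--Sobolev inequality, two particles in a cube of side $r'$ have energy at least $c\min\{1,r'^{-3}\}$. Grouping them in pairs, $n$ particles have at least $(n-1)/2$ times this energy. For $N\ge2$ we divide the given cube into $m^3$ cubes, with $m=\lfloor(N/2)^{1/3}\rfloor$, and obtain the lower bound $cN\min\{1,N/r^3\}$. If $N/r^3$ exceeds a large constant, counting pairs in cells of diameter $1$ gives $\cU[\1_{B_1}]\ge cN^2/r^3$. This proves \eqref{eq:box}.

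Averaging \eqref{eq:box} over the translates of a grid gives $\cU[\1_{B_r}]\le Cr^3(\cK+\cU[\1_{B_1}])$. Since $\sigma>4$, a dyadic decomposition yields \eqref{eq:tail}.
\end{proof}

\begin{lemma}\label{lem:coercive}
Conditions {\rm(A1)} and {\rm(A2)} imply $\lambda_*(V)>0$. If $V$ is admissible, there are $0<\delta<1$ and $A,R\ge1$ such that for all $N$
\begin{gather}
V\ge-Aw\ \text{ on }\R^3,\qquad V\le Aw\ \text{ outside }B_R,\label{eq:Ra}\\
\cU[\min\{V,A\}]\ge\delta\,\cU[w]-AN,\label{eq:Rb}\\
H_N\ge\delta\,(\cK+\cU[w]).\label{eq:Rc}
\end{gather}
\end{lemma}

\begin{proof}
The case $N=2$ of (A2) shows that $V$ is bounded below, which gives \eqref{eq:Ra}. Counting pairs in unit cells gives $\cU[w]\le C(\cU[\1_{B_1}]+N)$, and hence \eqref{eq:Rb}. Put $v=\min\{V,A\}-\frac\delta2w$, so that $|v|\le Cw$.

Fix a cube $Q$ of side $r$. By \eqref{eq:Rb}, $\cU[v]>0$ on $Q^N$ for $N\ge N_0(r)$. In particular $\int_{Q^2}v(x-y)>0$. For $2\le N<N_0$, the lowest Neumann eigenvalue of $A'\cK+\cU[v]$ converges to the mean of $\cU[v]$ as $A'\to\infty$. So there is $A'=A'(r)$ such that $A'\cK+\cU[v]\ge0$ on $Q^N$ for all $N$.

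We now average over the translates of a grid, as in \cite{CLY}. This gives $A'\cK+\cU[v\theta_r]\ge0$ on $\R^{3N}$, where $\theta_r(x)=\prod_i(1-|x_i|/r)_+$. By \eqref{eq:tail} the factor $\theta_r$ can be removed at the cost $Cr^{-1}(\cK+\cU[w])$. For large $r$ we conclude that
$$\cU[V]\ge\tfrac\delta4\,\cU[w]-(A'+1)\cK .$$
Thus $\lambda_*>0$. Under (A3) we also have $H_N\ge c\,\cK$. Together these give \eqref{eq:Rc}, after decreasing $\delta$.
\end{proof}

By \eqref{eq:Rc} with $N=2$, the functional in \eqref{eq:a} is coercive. Its negative part is weakly continuous, because the embedding $\dot H^1(\R^3)\subset L^2(w\dd x)$ is compact. Hence it has a non-negative minimizer, and $\ao$ is continuous along increasing sequences of potentials. The next lemma adapts a result of Seiringer \cite{Sei12} to our class.

\begin{lemma}\label{lem:apos}
If $V$ is admissible, then $\ao(V-\delta w)\ge0$. Consequently the minimizer $\varphi$ of \eqref{eq:a} satisfies $8\pi\ao(V)\ge\delta\int w\varphi^2>0$.
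\end{lemma}

\begin{proof}
Let $V'=V-\delta w$ and suppose that $\ao(V')<0$. Then there is an even bounded $F\ge0$, equal to $1$ outside a ball $B_b$, with $e=\int(2|\nabla F|^2+V'F^2)<0$. Let $u$ be the normalized Dirichlet ground state of $\Lambda$, let $N=\lfloor KL\rfloor$, and put
$$\Psi=J\prod_{i=1}^Nu(x_i),\qquad J=\min_{i<j}\min\{F_{ij},1\}\cdot\max_{i<j}\max\{F_{ij},1\},\qquad F_{ij}=F(x_i-x_j).$$
Then $J\le CF_{ij}$ for each pair, and $|\nabla J|^2\le C\sum_{i<j}|\nabla F_{ij}|^2$. Moreover $J=F_{ij}$ unless some other pair is closer than $b$. In the product measure $\prod u(x_i)^2$, given $x_i$ and $x_j$, this exceptional event has probability $O(N^2/L^3)\to0$. The energy of $\Psi$ for the potential $V'$ is therefore
$$3\pi^2NL^{-2}\|\Psi\|^2+\int\big(|\nabla J|^2+\cU[V']J^2\big)\prod_iu(x_i)^2\le L^{-1}\big(CK+K^2(ce+o(1))\big).$$
This is negative for large $K$ and $L$, which contradicts \eqref{eq:Rc}.
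\end{proof}

\subsection{Few-Body Heat Kernels}

We call a \emph{bounded} even potential $V$ \emph{regular on $\Lambda$} if it satisfies \eqref{eq:Ra}, and if \eqref{eq:Rc} holds on $H^1_0(\Lambda^N)$ for all $N$ and on $H^1(\R^6)$ for $N=2$.

From here to the end of Section \ref{sec:pair}, $V$ is regular on $\Lambda$. Constants may depend on $\sigma,\delta,A,R$ and on fixed parameters such as $k$ and $\eps$. They never depend on $\sup V$ or $\Lambda$.

\begin{lemma}\label{lem:heat}
Let $p_s$ be the kernel of $e^{-sH_k}$ on $L^2(\Lambda^k)$, or on $L^2(\R^6)$ if $k=2$. For all $s>0$,
\begin{equation}\label{eq:gauss}
p_s(X,Y)+s|\partial_sp_s(X,Y)|\le Cs^{-3k/2}e^{-c|X-Y|^2/s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $d=3k$, $\phi_s=p_s(X,\cdot)$ and $\Xi(s)=\sup_{s'\le s}\|\phi_{s'}\|_1$. Since $\cU[V]\ge-C$, the kernel is bounded by a constant times the free one for $s\le1$. Since $H_k\ge\delta\cK$, Nash's argument \cite{Nash,Davies} gives $\|\phi_s\|_2\le C\,\Xi(s)s^{-d/4}$. Hence
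$$\langle\phi_s,\cU[w]\phi_s\rangle\le C\langle\phi_s,H_k\phi_s\rangle\le Cs^{-1}\|\phi_{s/2}\|_2^2\le C\,\Xi(s)^2s^{-1-d/2}.$$
Let $s\ge1$, $\theta=1/(4d)$, and let $B$ be the ball of radius $s^{1/2+\theta}$ around $X$. Then $\int_B\cU[w]\le Cs^{(d-3)(1/2+\theta)}$, so the Cauchy--Schwarz inequality gives
$$\int_B\cU[w]\phi_s\le C\,\Xi(s)s^{-9/8}.$$
Since $H_k\ge0$, the Davies--Gaffney estimate gives $\|e^{|\cdot-X|/\sqrt s}\phi_s\|_2\le C$. The integral of $\phi_s$ outside $B$ is thus at most $Cs^{d/4}e^{-s^\theta/2}$. By Duhamel's formula and $V\ge-Aw$,
$$\Xi(s)\le C+C\int_1^s\Xi(s')\,s'^{-9/8}\dd s'.$$
So $\Xi$ is bounded, and $p_s\le Cs^{-d/2}$.

The same bound holds for $(1+\delta')V$ with $\delta'=\delta/(2A)$, since this potential is regular with other constants. H\"older's inequality in the Feynman--Kac formula bounds $p_s$ by a geometric mean of its kernel and the free one. This gives the Gaussian bound for $p_s$. Finally, $|\partial_s^2p_s|\le Cs^{-2-d/2}$ by the spectral theorem. Interpolating on $[s,2s]$ between this bound and the one for $p_s$ gives the bound for $\partial_sp_s$.
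\end{proof}

\subsection{Scattering Problem}

Let $h=-2\Delta+V$ on $\R^3$. Integrating out the center of mass in \eqref{eq:gauss}, we see that $e^{-sh}$ and $she^{-sh}$ obey Gaussian bounds. In particular the kernel of $G=h^{-1}$ lies between $0$ and $C/|x-y|$. The minimizer of \eqref{eq:a} is
$$\varphi=1-GV=\lim_{s\to\infty}e^{-sh}1 ,$$
so $0\le\varphi\le C$. For $|v|\le Cw$, first order perturbation theory gives
\begin{equation}\label{eq:da}
8\pi\frac{\rm d}{{\rm d}\tau}\ao(V+\tau v)\Big|_{\tau=0}=\int v\varphi^2 .
\end{equation}
To measure the suppression caused by a high barrier, we put $\tilde V=V+Aw\ge0$, $\tilde h=-2\Delta+\tilde V$, and
$$q=q[V]=(1+\tilde h)^{-1}1=\int_0^\infty e^{-s}e^{-s\tilde h}1\dd s\in(0,1].$$
We also fix a point $x_0$ with $|x_0|=R+1$ and define $(\Pi u)(x)=u(x)-u(x_0)\varphi(x)/\varphi(x_0)$.

\begin{lemma}\label{lem:scat}
We have $\varphi,q\ge c$ outside $B_{R+1}$, $\varphi\le Cq$, and $\int(\tilde V+|V|)q\le C$. For every even bounded $g$ and $s\ge2$,
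\begin{equation}\label{eq:reg}
|(\Pi e^{-sh}g)(x)|\le C\|g\|_\infty\,\frac{\log s}{s}\,\jp x^2q(x).
\end{equation}
\end{lemma}

\begin{proof}
The lower bounds follow from the Feynman--Kac formula by keeping only the paths that avoid $B_R$. Since $(1+\tilde h)q=1$ and $q\ge c$ on $\partial B_{R+1}$, the maximum principle gives
\begin{equation}\label{eq:max}
\sup_{B_{R+1}}|u|/q\le C\sup_{B_{R+1}}(|u|+|hu|).
\end{equation}
In particular $\varphi\le Cq$.

Let $G_0=(-2\Delta)^{-1}$. We have $(1-2\Delta)^{-1}(\tilde Vq)=1-q\le1$, and $\tilde V\le2Aw$ outside $B_R$. This implies $\int(\tilde V+|V|)q\le C$ and $G_0(|V|q)\le C$. Similarly, $GV=1-\varphi$ implies $G|V|\le C$. Since $\sigma>4$, it follows that $G(|V|\jp\cdot^2)\le C$.

Now let $\|g\|_\infty=1$ and $u=e^{-sh}g$. Then $|hu|\le C/s$, and $|u|\le Cq$ by \eqref{eq:max}. The function $v=u+G_0(Vu)$ is even and bounded by $C$, and $-2\Delta v=hu$. We write
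$$v=e^{s\Delta}v-\int_0^se^{s'\Delta}\Delta v\dd s' .$$
Second differences of $e^{s'\Delta}$ with step $x$ have norm at most $C\min\{1,|x|^2/s'\}$ on $L^\infty$. So $\tilde v=v-v(0)$ satisfies
$$|\tilde v(x)|=\tfrac12|v(x)+v(-x)-2v(0)|\le C\jp x^2s^{-1}\log s .$$
Since $\varphi+G_0(V\varphi)=1$, the resolvent identity gives $u-v(0)\varphi=\tilde v-G(V\tilde v)$. Hence $u-v(0)\varphi$ obeys the same bound as $\tilde v$. By \eqref{eq:max} we may insert the factor $q(x)$, and \eqref{eq:reg} follows because $\Pi\varphi=0$.
\end{proof}

\subsection{Fock Space Formalism}

On the bosonic Fock space over $L^2(\Lambda)$, let $\cN$ be the number operator and let $\cH=\bigoplus_NH_N-\mu\cN$. By \eqref{eq:box} and \eqref{eq:Rc},
\begin{equation}\label{eq:qual}
H_N\ge\tfrac\delta2\cK+c_\Lambda N(N-1).
\end{equation}
So the Gibbs state $\Gamma=Z^{-1}e^{-\cH/T}$ exists for every $\mu$. We write $\langle\cdot\rangle$ for its expectations. With $a_X=a_{x_1}\cdots a_{x_k}$, the density matrices and correlation functions are
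$$\gamma_k(X,Y)=\langle a_X^*a_Y\rangle,\qquad\rho_k(X)=\gamma_k(X,X).$$
They are extended by zero outside $\Lambda$. By the Feynman--Kac formula, the Hilbert--Schmidt operator $\psi(X)=a_X\Gamma^{1/2}$ has a non-negative kernel. Hence $0\le\gamma_k(X,Y)\le\sqrt{\rho_k(X)\rho_k(Y)}$.

By \eqref{eq:qual}, the kernel of $e^{-H_N/T}$ is at most $(CN)^{CN}e^{-cN^2}$, with constants depending on $\Lambda$ and $T$. So the $\gamma_k$ are bounded and continuous in $\Lambda$, and all moments of $\cN$ are finite.

In Sections \ref{sec:local}--\ref{sec:pair} we assume that
\begin{equation}\label{eq:regime}
\mu\le\ell^{-2},\qquad0<T\le\ell^{-8/5}.
\end{equation}
Each statement holds for $\ell$ sufficiently large, depending on the same parameters as the constants.

\section{A-Priori Estimates for Local Particle Numbers}\label{sec:local}

Let $n_r(z)$ be the number of particles in $B_r(z)$. The main result of this section is the following lemma.

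\begin{lemma}\label{lem:numbers}
For every $k$, all $z\in\R^3$ and all $0<r\le\ell/2$,
\begin{equation}\label{eq:moments}
\langle n_r(z)^k\rangle\le C(1+r^2/\ell)^k .
\end{equation}
Moreover, there is $\alpha\in(0,1)$, independent of $k$, such that for all $z_1,\dots,z_k$
\begin{equation}\label{eq:rough}
\int_{B_1(z_1)\times\dots\times B_1(z_k)}\rho_k\le C\ell^{-\alpha k}.
\end{equation}
\end{lemma}

We first estimate the response of the free energy to a local external potential.

\begin{lemma}\label{lem:response}
Let $U\ge0$ be bounded and supported in $\bigcup_{j=1}^k\overline{B_\ell(z_j)}$, with $U\le\frac\delta4(-\Delta)$ on $\R^3$. Then $Z_U=\tr e^{-(\cH-\dG(U))/T}$ satisfies $T\log(Z_U/Z)\le Ck/\ell$.
\end{lemma}

\begin{proof}
In this proof, $\Gamma$, $\langle\cdot\rangle$, $\rho_1$ and $\rho_2$ refer to the Gibbs state of $\cH-\dG(U)$. It minimizes
$$\cF(\Gamma)=\tr(\cH-\dG(U))\Gamma-TS(\Gamma),$$
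where $S$ is the entropy. By the variational principle $T\log(Z_U/Z)\le\int U\rho_1$, so it suffices to bound this integral.

Let $0<\vartheta<1/2$. Choose smooth $\chi,\eta\ge0$ with $\chi^2+\eta^2=1$, $\chi=1$ on $B_\ell$, $\chi=0$ outside $B_{(1+\vartheta)\ell}$, and gradients bounded by $C/(\vartheta\ell)$. Let $\chi_z,\eta_z$ be their translates, and let $\Gamma_\chi,\Gamma_\eta$ be the corresponding localizations of $\Gamma$ in Fock space \cite{Lewin}. Their density matrices are $\chi_z^{\otimes m}\gamma_m\chi_z^{\otimes m}$ and $\eta_z^{\otimes m}\gamma_m\eta_z^{\otimes m}$, and $S(\Gamma)\le S(\Gamma_\chi)+S(\Gamma_\eta)$. By the IMS formula,
$$\cF(\Gamma)\ge\cF(\Gamma_\chi)+\cF(\Gamma_\eta)-C_\vartheta\ell^{-2}\langle n_{2\ell}(z)\rangle-A\iint\chi_z^2(x)\eta_z^2(y)w(x-y)\rho_2(x,y).$$
By minimality, $\cF(\Gamma_\eta)\ge\cF(\Gamma)$. This leaves an upper bound on $\cF(\Gamma_\chi)$.

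For a lower bound on $\cF(\Gamma_\chi)$ we use \eqref{eq:Rc}, split into four parts:
\begin{itemize}
\item $\frac\delta2\cK\ge2\,\dG(U)$, by assumption.
\item $\frac\delta4\cK$ controls the entropy up to $CT^{5/2}\ell^3\le C/\ell$, by the ideal gas bound in a Dirichlet cube of side $4\ell$.
\item $\frac\delta4(\cK+\cU[w])\ge c\ell^{-3}\cN(\cN-1)$ in that cube, by \eqref{eq:box}.
\item $\frac{3\delta}4\cU[w]$ is kept.
\end{itemize}
Using also $\mu\le\ell^{-2}$, we obtain for every $z$
\begin{align}
&\int\chi_z^2U\rho_1+c\iint\chi_z^2(x)\chi_z^2(y)w(x-y)\rho_2+c\ell^{-3}\langle n_\ell(z)^2\rangle\nonumber\\
&\qquad\le C\ell^{-1}+C_\vartheta\ell^{-2}\langle n_{2\ell}(z)\rangle+A\iint\chi_z^2(x)\eta_z^2(y)w(x-y)\rho_2 .\label{eq:localineq}
\end{align}

We integrate \eqref{eq:localineq} against $\ell^{-3}\omega(z)\dd z$, where $\omega(z)=\sum_jw((z-z_j)/\ell)$. This weight is at least $c$ on the support of $U$. It changes by a bounded factor over distances of order $\ell$, and $\int\ell^{-3}\omega\le Ck$. Put
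$$I=\iint_{|x-y|\le\vartheta\ell}\omega(x)w(x-y)\rho_2(x,y),\qquad D=\int\ell^{-3}\omega(z)\langle n_\ell(z)^2\rangle\dd z .$$
If $|x-y|\le\vartheta\ell$, then $\chi_z(x)\eta_z(y)\ne0$ only on a set of $z$ of volume $C\vartheta\ell^3$. These pairs contribute at most $C\vartheta I$ on the right-hand side. For the other pairs $w(x-y)\le C_\vartheta\ell^{-\sigma}w((x-y)/\ell)$. By $2n_\ell(z)n_\ell(z')\le n_\ell(z)^2+n_\ell(z')^2$ and $w*w\le Cw$, they contribute at most $C_\vartheta\ell^{-\sigma}D$. Thus
$$c\int U\rho_1+cI+c\ell^{-3}D\le Ck\ell^{-1}+C_\vartheta\ell^{-2}\sqrt{kD}+C\vartheta I+C_\vartheta\ell^{-\sigma}D .$$
Choosing first $\vartheta$ small and then $\ell$ large gives $\int U\rho_1\le Ck/\ell$.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $u\ge0$ be Lipschitz, and suppose that $U=|\nabla u|^2+u/\ell$ satisfies the assumptions of Lemma \ref{lem:response}. Then $\langle e^{\dG(u)}\rangle\le e^{Ck}$.
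\end{lemma}

\begin{proof}
We work in a fixed particle number sector. For $0\le s\le\ell$ let $Q(s)=e^{s\,\dG(u)/\ell}e^{-s\cH}$. Then $Q'=-\mathcal B(s)Q$, where
$${\rm Re}\,\mathcal B(s)=\cH-\dG\big((s/\ell)^2|\nabla u|^2+u/\ell\big)\ge\cH-\dG(U).$$
Let $E_1\le E_2\le\dots$ be the eigenvalues of $\cH-\dG(U)$. We pass to the $m$-th antisymmetric tensor power and use Gr\"onwall's lemma. This shows that the product of the $m$ largest singular values of $Q(\ell)$ is at most $e^{-\ell(E_1+\dots+E_m)}$.

By Weyl's majorization theorem \cite[Chapter 1]{Simon}, every Schatten norm of $Q(\ell)$ is bounded by that of $e^{-\ell(\cH-\dG(U))}$. Since $\ell T\le1$, H\"older's inequality, for traces and then for the sum over sectors, gives
$$\tr e^{\dG(u)}e^{-\cH/T}=\tr Q(\ell)e^{-(1/T-\ell)\cH}\le Z_U^{\ell T}Z^{1-\ell T}.$$
The claim now follows from Lemma \ref{lem:response}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:numbers}]
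For $\sqrt\ell\le r\le\ell/2$ take $u(x)=c\,\ell r^{-2}(2-|x-z|/r)_+$. Then $U\le3c\,r^{-2}\1_{B_{2r}(z)}$, so Hardy's inequality allows us to apply Lemma \ref{lem:exp} if $c$ is small. We obtain $\langle\exp(c\,\ell r^{-2}n_r(z))\rangle\le C$. This proves \eqref{eq:moments}, since smaller $r$ are covered by monotonicity.

For \eqref{eq:rough} let $P(x)=\ell^{1/4}\sum_j\jp{x-z_j}^{-1}$ and $u=8\alpha(\log P)_+$. The function $P$ is positive and superharmonic. Hence $-\Delta\sqrt P\ge\frac14|\nabla\log P|^2\sqrt P$, which implies $|\nabla\log P|^2\le4(-\Delta)$. So $|\nabla u|^2\le\frac\delta8(-\Delta)$ for a suitable $\alpha$ that depends only on $\delta$.

The function $u$ is supported within distance $k\ell^{1/4}$ of the $z_j$. Thus $\|u/\ell\|_{3/2}\to0$ as $\ell\to\infty$, and $u/\ell\le\frac\delta8(-\Delta)$ by Sobolev's inequality. Finally, $u\ge\alpha\log\ell$ on $\bigcup_jB_1(z_j)$. If $n$ is the number of particles in this set, Lemma \ref{lem:exp} gives $\langle\ell^{\alpha n}\rangle\le C$. Now \eqref{eq:rough} follows from $n(n-1)\cdots(n-k+1)\le C\ell^{\alpha(n-k)}$.
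\end{proof}

\section{Bounds on the Correlation Functions}\label{sec:corr}

In addition to \eqref{eq:regime}, we assume from now on that $\rho=\langle\cN\rangle/L^3\le\ell^{-2}$, and that $L$ is large depending on $\ell$. We fix a small $\eps>0$ and put
$$\rho_*=\rho+\ell^{-12/5},\qquad t=\ell^{2-\eps}.$$
It is useful to average over the position of the box. A superscript $\xi$ refers to the Gibbs state in $\Lambda+\xi$, and we write
$$\E=L^{-3}\int_{\R^3}\dd\xi,\qquad\bar\gamma_k=\E\gamma_k^\xi,\qquad\bar\rho_k=\E\rho_k^\xi .$$
These functions are translation invariant, and $\bar\rho_1=\rho$. This section is devoted to the following lemma.

\begin{lemma}\label{lem:corr}
For every $k\ge2$ we have $\bar\rho_k(X)\le C\rho_*t^{1-k}q(x_1-x_2)^2$.
\end{lemma}

\subsection{A Differential Inequality}

For finite real measures $\Phi,\Psi$ on $\Lambda^k$ we put $a(\Phi)=\int\Phi(X)a_X$, $\gamma_k(\Phi,\Psi)=\langle a(\Phi)^*a(\Psi)\rangle$, and
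$$\cR_k(\Phi,\Psi)=\sum_{i=1}^k\iiint\Phi(X)\Psi(Y)V(y_i-z)\,\gamma_{k+1}\big((X,z),(Y,z)\big)\dd z .$$
For $\Phi,\Psi$ in the domain of $H_k$, the commutation relations give
\begin{equation}\label{eq:comm}
\big\langle a(\Phi)^*[a(\Psi),\cH]\big\rangle=\gamma_k\big(\Phi,(H_k-k\mu)\Psi\big)+\cR_k(\Phi,\Psi).
\end{equation}
The left-hand side is symmetric in $\Phi$ and $\Psi$, because $\Gamma$ commutes with $\cH$. Hence
\begin{equation}\label{eq:stat}
\gamma_k(H_k\Phi,\Psi)-\gamma_k(\Phi,H_k\Psi)=\cR_k(\Phi,\Psi)-\cR_k(\Psi,\Phi).
\end{equation}

For a finite real measure $\Phi$ let
$$\Phi_s=e^{-sH_k}\Phi,\qquad y(s)=\gamma_k(\Phi_s,\Phi_s),\qquad\tilde y(s)=\langle a(\Phi_s)a(\Phi_s)^*\rangle .$$
Let $E_n$ be the eigenvalues of $\cH$, and let $b_{mn}$ be the matrix elements of $a(\Phi_s)$ in its eigenbasis. The weights $Z^{-1}e^{-E_n/T}|b_{mn}|^2$ have sum $y$. For $\Phi=\Psi=\Phi_s$, the left-hand side of \eqref{eq:comm} is the weighted sum of $E_n-E_m$, while $\tilde y$ is the weighted sum of $e^{(E_n-E_m)/T}$. Jensen's inequality therefore gives
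\begin{equation}\label{eq:ode}
-\tfrac12y'(s)\le k\mu y-\cR_k(\Phi_s,\Phi_s)+Ty\log(\tilde y/y).
\end{equation}
This is the energy--entropy inequality. By Wick ordering, with $\Phi_s$ symmetrized and $\gamma_0=1$,
\begin{equation}\label{eq:wick}
\tilde y-y=\sum_{j=1}^k\binom kj^2j!\int_{\Lambda^j}\gamma_{k-j}\big(\Phi_s(X',\cdot),\Phi_s(X',\cdot)\big)\dd X' .
\end{equation}

If $\Phi_s\ge0$, only the negative part of $V$ matters in \eqref{eq:ode}. With the multiplication operator $\cW_Y=\sum_i\dG(w(y_i-\cdot))$ and the Hilbert--Schmidt inner product,
\begin{equation}\label{eq:Rneg}
-\cR_k(\Phi_s,\Phi_s)\le A\int\Phi_s(Y)\big\langle a(\Phi_s)\Gamma^{1/2},\cW_Y\psi(Y)\big\rangle\dd Y .
\end{equation}
We use Gr\"onwall's lemma in the following form. Let $y\ge0$ be bounded, and suppose that $-y'\le g_0y+g_1\sqrt y+g_2$ on $(0,s_1)$, with $g_i\ge0$ and $\int g_0\le C$. Then
\begin{equation}\label{eq:gron}
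y(0)\le C\Big(y(s_1)+\Big(\int_0^{s_1}g_1\Big)^2+\int_0^{s_1}g_2\Big).
\end{equation}

\begin{lemma}\label{lem:pointwise}
For every $k$ we have $\rho_k\le C$.
\end{lemma}

\begin{proof}
Take $\Phi=\delta_X$, so that $y(0)=\rho_k(X)$, and let $s\le1$. By \eqref{eq:moments}, all moments of the particle numbers in unit balls are bounded. Together with \eqref{eq:gauss} and \eqref{eq:wick} this gives $y(1)\le C$ and $\tilde y(s)\le Cs^{-3k}$. Hence $y\log(\tilde y/y)\le Cs^{-1/2}y+1$.

In \eqref{eq:Rneg} all kernels are non-negative, so we may insert $\cW_Y\le s^{-1/2}+s^k\cW_Y^{2k+1}$. The integral of $\|\cW_Y^{2k+1}\psi(Y)\|^2$ over a product of unit balls is again bounded by such moments. Hence
$$\int\Phi_s(Y)\|\cW_Y^{2k+1}\psi(Y)\|\dd Y\le Cs^{-3k/4}.$$
Altogether $-y'\le C(s^{-1/2}y+\sqrt y+1)$, and \eqref{eq:gron} gives the claim.
\end{proof}

\subsection{The Averaged Hierarchy}

From now on a test measure is a family $\Phi=(\Phi^\xi)$, where $\Phi^\xi$ lives on $(\Lambda+\xi)^k$, and $H_k$ acts on $\Phi^\xi$ with Dirichlet conditions on that box. For example, $\delta_X$ stands for the point mass if $X\in(\Lambda+\xi)^k$ and for zero otherwise. All our families are derived from a single $\delta_X$. They therefore vanish outside a set of $\xi$ of $\E$-measure at most $1$.

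Let $\|\Phi\|$ be the infimum of the masses of positive measures that dominate all $|\Phi^\xi|$. By \eqref{eq:gauss},
\begin{equation}\label{eq:L1}
\|\Phi_s\|\le C\|\Phi\|,\qquad\|H_k\Phi_s\|\le Cs^{-1}\|\Phi\| .
\end{equation}
Put $m_1=\rho_*$ and $m_k=\sup\bar\rho_k$ for $k\ge2$. Then $\E|\gamma_k(\Phi,\Psi)|\le m_k\|\Phi\|\|\Psi\|$.

\begin{lemma}\label{lem:ode}
Let $k\ge2$, $\bar y=\E y$ and $\Theta_k=\sum_{j=1}^{k-1}\ell^{-2j}m_{k-j}$. There is $\zeta\ge0$ with $\int_0^{\ell^2}\zeta\le C$ such that
\begin{equation}\label{eq:odebar}
-\tfrac12\bar y'\le\zeta\bar y-\E\cR_k(\Phi_s,\Phi_s)+C\min\big\{\cT,\sqrt{\bar y\cT}\big\},\qquad\cT(s)=\ell^{-2}\Theta_k\|\Phi_{s/2}\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $b(s)=1+(Ts)^{-3k/2}$ and $v=(\tilde y-y)/b$. Since $\tilde y/y\le b(1+v/y)$,
$$y\log(\tilde y/y)\le y\log b+\min\{v,\sqrt{yv}\}.$$
We take $\zeta=k\ell^{-2}+T\log b$. The integral $\int_0^\infty T\log b\dd s$ is a constant that depends only on $k$.

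By \eqref{eq:gauss}, the marginal in $j$ variables of the envelope of $\Phi_s$ has $L^2$-norm at most $Cs^{-3j/4}\|\Phi_{s/2}\|$. Since $s^{-3j/2}\le bT^{3j/2}$, formula \eqref{eq:wick} gives
$$T\,\E v\le C\Big(\sum_{j=1}^{k-1}T^{1+3j/2}m_{k-j}+T^{1+3k/2}\Big)\|\Phi_{s/2}\|^2 .$$
By \eqref{eq:regime}, $T^{1+3j/2}\le\ell^{-2-2j}$ for $j\ge1$, and $T^{1+3k/2}\le\rho_*\ell^{-2k}$ for $k\ge2$. Thus $T\,\E v\le C\cT$, and the claim follows by averaging \eqref{eq:ode}.
\end{proof}

We apply Lemma \ref{lem:ode} to $\Phi=\delta_X$ on the interval $(0,r^2)$, where $0<r\le\ell$. Here $-\E\cR_k\le Cm_{k+1}$, since $V\ge-Aw$. Moreover $\bar y(r^2)\le C\cA_k(r)$ by \eqref{eq:gauss}, where
$$\cA_k(r)=\sup_{z_1,\dots,z_k}r^{-3k}\int_{B_r(z_1)\times\dots\times B_r(z_k)}\bar\rho_k .$$
Now \eqref{eq:gron} gives the hierarchy
\begin{equation}\label{eq:hier}
m_k\le C\Big(\cA_k(r)+r^2m_{k+1}+\sum_{j=1}^{k-1}\ell^{-2j}m_{k-j}\Big),\qquad k\ge2 .
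\end{equation}

\subsection{Proof of Lemma \ref{lem:corr}}

{\bf Step 1: The bootstrap.} Call $\theta\in[0,2)$ \emph{good} if $m_k\le C_k\ell^{-\theta k}$ for every $k$. Let $\theta$ be good and $\theta\le\theta'<2$. Let $r=\ell^x$ with $2x<\theta$, and let $\ell^{-1}\le b\le2$. We claim that
\begin{equation}\label{eq:boot}
m_1\le Cb\ell^{-\theta'}\ \text{ and }\ \cA_k(r)\le C_kb\ell^{-\theta'k}\ \ \forall k\ge2\quad\Longrightarrow\quad m_k\le C_kb\ell^{-\theta'k}\ \ \forall k .
\end{equation}
Indeed, by \eqref{eq:hier} the numbers $N_n=\max_{k\le n}\ell^{\theta'k}m_k$ satisfy
$$N_n\le C_n\big(b+r^2\ell^{-\theta'}N_{n+1}+\ell^{\theta'-2}N_n\big).$$
The last term can be absorbed for large $\ell$. We iterate $j$ times and use $N_{n+j}\le C\ell^{(\theta'-\theta)(n+j)}$. This gives $N_n\le Cb+C\ell^{2n-(\theta-2x)j}$, and \eqref{eq:boot} follows by taking $j$ large.

By Lemma \ref{lem:pointwise}, $\theta=0$ is good. By \eqref{eq:rough} we can apply \eqref{eq:boot} with $b=1$, $x=-\alpha/6$ and $\theta'=\alpha/2$. So some positive exponent is good.

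For $0<x<1$, the bound \eqref{eq:moments} gives $\cA_k(\ell^x)\le C\ell^{-k\min\{3x,1+x\}}$. Thus if $\theta>0$ is good, so is every exponent below $\min\{3\theta/2,1+\theta/2\}$. This number exceeds $\theta$ as long as $\theta<2$. Hence every $\theta<2$ is good.

\medskip\noindent
{\bf Step 2: Using the mean density.} Let $r=\ell^x$ with $x=1-\eps/3$, let $p=3/\eps$, and write $n_j=n_r(z_j)$. We have $\E\langle n_1\rangle=\rho|B_r|$. By H\"older's inequality and \eqref{eq:moments},
$$\E\langle n_1\cdots n_k\rangle\le\big(\E\langle n_1\rangle\big)^{1-1/p}\big(\E\langle n_1(n_2\cdots n_k)^p\rangle\big)^{1/p}\le C(\rho r^3)^{1-1/p}(r^2/\ell)^{k-1+1/p}.$$
Hence $\cA_k(r)\le Cb\,\ell^{-(1+x)k}$ with $b=(\rho_*\ell^2)^{1-1/p}$. We apply \eqref{eq:boot} with $\theta=\theta'=1+x$. Since $b\le\rho_*\ell^{2+1/p}$, we obtain
\begin{equation}\label{eq:mk}
m_k\le C\rho_*t^{1-k}\qquad\text{for all }k\ge1 .
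\end{equation}

\medskip\noindent
{\bf Step 3: The factor $q$.} Take $\Phi=\delta_X$ and $s\le1$. We have $\cU[V]\ge\tilde V(x_1-x_2)-C$, so the Feynman--Kac formula gives $\|\Phi_s\|\le C(e^{-s\tilde h}1)(x_1-x_2)$. The function $e^{-s\tilde h}1$ decreases in $s$. Therefore
$$\|\Phi_1\|+\int_0^1\big(\|\Phi_s\|+\|\Phi_{s/2}\|\big)\dd s\le Cq(x_1-x_2).$$
Moreover $\E\|\cW_Y\psi(Y)\|^2\le C(m_{k+1}+m_{k+2})$. So \eqref{eq:Rneg}, \eqref{eq:mk}, and the second term of the minimum in \eqref{eq:odebar} give
$$-\tfrac12\bar y'\le\zeta\bar y+C\sqrt{\bar y}\,(\rho_*t^{1-k})^{1/2}\big(\|\Phi_s\|+\|\Phi_{s/2}\|\big).$$
Since $\bar y(1)\le m_k\|\Phi_1\|^2$, the lemma follows from \eqref{eq:gron}.\qed

\section{The Pair Correlation Function}\label{sec:pair}

We keep the assumptions of Section \ref{sec:corr}. We write $X(x)=(x/2,-x/2)$ and $\bar\rho_2(x)=\bar\rho_2(X(x))$.

\begin{proposition}\label{prop:contact}
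With $\cC=\bar\rho_2(x_0)/\varphi(x_0)^2$ we have, for all $x\in\R^3$,
\begin{equation}\label{eq:contact}
\big|\bar\rho_2(x)-\cC\varphi(x)^2\big|\le C\rho_*t^{-1}q(x)\min\big\{q(x),\,t^{2\eps-1}\jp x^2\big\}.
\end{equation}
\end{proposition}

Let $E=\rho_*t^{-2}$, $s_0=t^{-3}$ and $\phi_s^X=e^{-sH_2}\delta_X$. We first show that $\gamma_2$ almost solves the zero-energy equation.

\begin{lemma}\label{lem:harm}
For all $X,Y$,
$$\E|\gamma_2(H_2\phi^X_{s_0},\delta_Y)|\le CEt^{\eps},\qquad\E|\gamma_2(\delta_X-\phi_{s_0}^X,\delta_Y)|\le C\rho_*t^{-3}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:corr}, $\bar\gamma_3((X,z),(Y,z))\le CEq(y_i-z)$ for $i=1,2$. Since $\int|V|q\le C$, we obtain
\begin{equation}\label{eq:R2}
\E|\cR_2(\Phi,\Psi)|\le CE\|\Phi\|\|\Psi\|,
\end{equation}
with no sign condition on $\Phi$ and $\Psi$. We also have $\ell^{-2}\Theta_2\le E$ and $m_2\le CEt$. So Lemma \ref{lem:ode} on $(0,t)$, together with \eqref{eq:gron} and \eqref{eq:L1}, gives
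$$\E\gamma_2(\Phi,\Phi)\le Cm_2\|\Phi_t\|^2+CE\int_0^t\|\Phi_{s}\|^2\dd s\le CE\int_0^t\|\Phi_s\|^2\dd s .$$
By \eqref{eq:L1}, $\|H_2\phi^X_{s+s'}\|\le C/(s+s')$ and $\|\phi^X_{s'}-\phi^X_{s+s'}\|\le C\min\{1,s/s'\}$. Hence
\begin{equation}\label{eq:two}
\E\gamma_2(H_2\phi_s^X,H_2\phi_s^X)\le CE/s,\qquad\E\gamma_2(\delta_X-\phi_s^X,\delta_X-\phi_s^X)\le CEs .
\end{equation}
The second claim of the lemma now follows from the Cauchy--Schwarz inequality.

For the first claim let $e(s)=\sup_{X,Y}\E|\gamma_2(H_2\phi_s^X,\delta_Y)|$. Then $e(t)\le Cm_2/t\le CE$. For $s<s'\le t$ we write
$$\gamma_2(H_2\phi_s^X,\delta_Y)=\gamma_2(H_2\phi_s^X,\delta_Y-\phi_{s'}^Y)+\gamma_2(H_2\phi_s^X,\phi_{s'}^Y).$$
The first term is estimated by \eqref{eq:two}. In the second we move $H_2$ to the other argument, using \eqref{eq:stat} and \eqref{eq:R2}. This gives
$$e(s)\le CE\sqrt{s'/s}+Ce(s').$$
We go from $t$ to $s_0$ in $n=\lceil2/\eps\rceil$ steps of equal ratio $t^{4/n}$ and find $e(s_0)\le CEt^\eps$.
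\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contact}]
By Lemmata \ref{lem:scat} and \ref{lem:corr}, the left-hand side of \eqref{eq:contact} is at most $C\rho_*t^{-1}q(x)^2$. This proves the claim if $|x|>\ell$ or $q(x)\le t^{-1}$. So let $|x|\le\ell$ and $q(x)>t^{-1}$.

Fix $Y\in\{X(x),X(x_0)\}$, and put
$$u^\xi(X)=\gamma_2^\xi(\phi_{s_0}^X,\delta_Y),\qquad g^\xi(X)=\gamma_2^\xi(H_2\phi_{s_0}^X,\delta_Y).$$
Since $g^\xi=H_2u^\xi$,
\begin{equation}\label{eq:duh}
u^\xi=e^{-tH_2}u^\xi+\int_0^te^{-sH_2}g^\xi\dd s .
\end{equation}

We evaluate \eqref{eq:duh} at $X(x)$ and at $X(x_0)$, and replace the Dirichlet semigroup by the one on $\R^6$. To justify this, note that $u^\xi$ and $g^\xi$ are bounded by $C/s_0$, by Lemma \ref{lem:pointwise}, and vanish unless $Y\in(\Lambda+\xi)^2$. Among these $\xi$, those with $B_{\sqrt L}\not\subset\Lambda+\xi$ have $\E$-measure $O(L^{-1/2})$. For the others, the $L^1$-distance between the two heat kernels tends to zero as $L\to\infty$, uniformly for $s\le t$. This follows from the Feynman--Kac formula and $V\ge-A$. For $L$ large depending on $\ell$, the replacement thus changes the average of \eqref{eq:duh} by at most $\rho_*t^{-3}$.

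The averages $u=\E u^\xi$ and $g=\E g^\xi$ are symmetric functions on $\R^6$. By \eqref{eq:mk} and Lemma \ref{lem:harm}, $|u|\le CEt$ and $|g|\le CEt^\eps$. Separating the center of mass, we have $(e^{-sH_2}g)(X(\cdot))=e^{-sh}g_s$, where $g_s$ is even and $\|g_s\|_\infty\le\|g\|_\infty$. The same holds for $u$.

We now apply $\Pi$. For $s\ge2$ we use \eqref{eq:reg}. For $s\le2$ we use $\varphi\le Cq$ and $\int_0^2e^{-sh}1\dd s\le Cq$. Together with the second bound in Lemma \ref{lem:harm}, this gives
$$\Big|\bar\gamma_2(X(x),Y)-\frac{\varphi(x)}{\varphi(x_0)}\bar\gamma_2(X(x_0),Y)\Big|\le CEt^\eps(\log t)^2\jp x^2q(x)+C\rho_*t^{-3}\le CEt^{2\eps}\jp x^2q(x).$$
Finally we add this estimate for $Y=X(x)$ to $\varphi(x)/\varphi(x_0)$ times the estimate for $Y=X(x_0)$. Since $\bar\gamma_2$ is symmetric, the mixed terms cancel, and \eqref{eq:contact} follows.
\end{proof}

\section{Proof of Theorem \ref{thm:univ}}\label{sec:univ}

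We return to admissible, possibly unbounded, potentials. It suffices to consider $T>0$. Indeed, \eqref{eq:Rc} gives for $0<\eta<1$
$$(1-\eta)f_V(\rho,0)-C\eta^{-3/2}T^{5/2}\le f_V(\rho,T)\le f_V(\rho,0),$$
so $f_V$ is continuous at $T=0$. We write $V\sim W$ if the conclusion of Theorem \ref{thm:univ} holds for all $\kappa<(\sigma-1)/2$. This is an equivalence relation. We first treat potentials that are close to each other.

\begin{lemma}\label{lem:close}
Given $\delta,A,R$ there is $c_*>0$ with the following property. If $V$ and $W$ satisfy \eqref{eq:Ra}--\eqref{eq:Rc}, $\ao(V)=\ao(W)$, and $\ao(\max\{V,W\})<\ao(V)+c_*$, then $V\sim W$.
\end{lemma}

\begin{proof}
For a potential $U$ let $p_\Lambda(\mu)=TL^{-3}\log Z$ be the pressure, and put
$$f_\Lambda[U]=\sup_\mu\{\mu\rho-p_\Lambda(\mu)\}.$$
By the equivalence of ensembles, $f_\Lambda[V]\to f_V(\rho,T)$ as $L\to\infty$, and likewise for $W$. We fix a large $L$.

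\medskip\noindent
{\bf Step 1: Truncation.} Let $V_M=\min\{V,M\}$. For large $M$, this potential satisfies \eqref{eq:Rc} with $2\delta/3$ in place of $\delta$, on $\Lambda^N$ for all $N$ and on $\R^6$ for $N=2$. For $N\ge N_0(\Lambda)$ this follows from \eqref{eq:Rb}. In the finitely many remaining cases it follows from monotone convergence and the compactness of the embeddings $H_0^1(\Lambda^N)\subset L^2$ and $\dot H^1(\R^3)\subset L^2(w\dd x)$. The same holds for $W_M$.

Let $U_0$ be either $V_M$ or $W_M$, and let $U_1=\max\{V_M,W_M\}$. Every even potential between $U_0-\frac\delta3w$ and $U_1+\frac\delta3w$ is then regular on $\Lambda$, with constants $\delta/3$, $A+1$, $R$. We use these constants in the definitions of $q$ and $\tilde U_1$ below.

\medskip\noindent
{\bf Step 2: The path.} Let $q_0=q[U_0]$ and $q_1=q[U_1]$. For $0\le\tau\le1$ put
$$q_\tau=(1-\tau)q_0+\tau q_1,\qquad U_\tau=\frac{(1-\tau)q_0U_0+\tau q_1U_1}{q_\tau}.$$
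Then $U_0\le U_\tau\le U_1$, and $q[U_\tau]=q_\tau$ by linearity. Moreover $\dot U_\tau=(U_1-U_0)q_0q_1/q_\tau^2$. Since $0\le U_1-U_0\le\tilde U_1$, we obtain
\begin{equation}\label{eq:path}
0\le\dot U_\tau q_\tau^2\le\tilde U_1q_1,\qquad\dot U_\tau q_\tau\le\frac{\tilde U_1q_1}{1-\tau}.
\end{equation}

By \eqref{eq:da} and Lemma \ref{lem:scat}, $-\partial_\beta\ao(U_\tau-\beta w)\ge c_1>0$ for $|\beta|\le\delta/3$. We take $c_*=c_1\delta/3$. For large $M$ we have $|\ao(U_\tau)-\ao(V_M)|<c_*$. So there is a unique $\beta(\tau)\in(-\delta/3,\delta/3)$ such that
$$\hat U_\tau=U_\tau-\beta(\tau)w$$
has scattering length $\ao(V_M)$. The function $\beta$ is $C^1$.

Let $q$ and $\varphi$ refer to $\hat U_\tau$. Then $(1+\tilde h[U_\tau])q=1+\beta wq\le2$, where $\tilde h[U_\tau]$ is the operator $\tilde h$ for $U_\tau$. Hence $q\le2q_\tau$. By \eqref{eq:da},
\begin{equation}\label{eq:orth}
\int\big(\dot U_\tau-\dot\beta w\big)\varphi^2=0 .
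\end{equation}
With \eqref{eq:path} and Lemma \ref{lem:scat} this gives $|\dot\beta|\le C$.

\medskip\noindent
{\bf Step 3: The chemical potential.} Let $\mu$ be the maximizer in $f_\Lambda[\hat U_\tau]$. The corresponding Gibbs state has mean density $\rho$.

By \eqref{eq:Ra} and \eqref{eq:tail}, $H_N$ is at most a constant times the Hamiltonian of hard spheres of diameter $R$. Let $\rho'=2(\rho+T^{5/4})$. For large $L$, Dyson's bound \cite{Dyson} gives $p_\Lambda(\mu)\ge\frac34\mu\rho'-C\rho'^2$ if $\mu\ge0$. On the other hand, $\mu\rho-p_\Lambda(\mu)\ge-p_\Lambda(0)\ge-CT^{5/2}$ by \eqref{eq:Rc}. Hence $\mu\le C_1(\rho+T^{5/4})$ for some $C_1\ge1$.

We define $\ell$ by $\ell^{-2}=C_1(\rho+T^{5/4})$. Then the assumptions of Sections \ref{sec:local}--\ref{sec:pair} hold along the whole path, and $\rho_*\le C(\rho+T^{3/2})$. The required size of $L$ does not depend on $M$ or $\tau$.

\medskip\noindent
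{\bf Step 4: Differentiation.} By the Feynman--Hellmann formula and \eqref{eq:orth},
$$\frac{\rm d}{{\rm d}\tau}f_\Lambda[\hat U_\tau]=\frac12\int\big(\dot U_\tau-\dot\beta w\big)\big(\bar\rho_2-\cC\varphi^2\big).$$
Let $0<\kappa'<(\sigma-3)/2\le1$. By Proposition \ref{prop:contact} and \eqref{eq:path}, the absolute value of this expression is at most
$$C\rho_*t^{-1}\int(\tilde U_1q_1+w)\min\Big\{1,\frac{t^{2\eps-1}\jp x^2}{1-\tau}\Big\}\dd x\le C\rho_*t^{-1}\Big(\frac{t^{2\eps-1}}{1-\tau}\Big)^{\kappa'}.$$
Here we used $\min\{1,v\}\le v^{\kappa'}$, the bound $\int\tilde U_1q_1\le C$, and $\tilde U_1\le Cw$ outside $B_R$. The right-hand side is integrable in $\tau$. Given $\kappa<(\sigma-1)/2$, we choose $\kappa'>\kappa-1$ and then $\eps$ small, and obtain
$$\big|f_\Lambda[\hat U_1]-f_\Lambda[\hat U_0]\big|\le C\rho_*\ell^{-2\kappa}.$$

The two choices of $U_0$ lead to the same endpoint $\hat U_1$. The starting points are $V_M$ and $W_M-\beta_Mw$. Since $\ao(V_M)$ and $\ao(W_M)$ have the same limit, $\beta_M\to0$. As $M\to\infty$ at fixed $\Lambda$, the eigenvalues of $H_N$ for these potentials converge to those for $V$ and $W$. By \eqref{eq:qual} the pressures converge, and so do their Legendre transforms at $\rho$. Hence $|f_\Lambda[V]-f_\Lambda[W]|\le C\rho_*\ell^{-2\kappa}$, and we let $L\to\infty$.
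\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm:univ}]
The dilation $V^{(\lambda)}=\lambda^{-2}V(\cdot/\lambda)$ preserves admissibility, and
$$\ao(V^{(\lambda)})=\lambda\ao(V),\qquad f_{V^{(\lambda)}}(\rho,T)=\lambda^{-5}f_V(\lambda^3\rho,\lambda^2T).$$
So dilations preserve the relation $\sim$. By Lemma \ref{lem:apos}, each admissible $V$ has a dilation $V^\circ$ with scattering length $1$. It suffices to show that $V^\circ\sim(V')^\circ$ whenever $V\le V'$ are admissible, because we may compare both $V$ and $W$ with $V'=\max\{V,W\}$.

For $s\in[0,\infty]$ let $V_s=\min\{V',V+sw\}$. This family increases from $V$ to $V'$. The function $s\mapsto\ao(V_s)$ is continuous at $\infty$ by monotone convergence. It is Lipschitz on $[0,\infty)$, by using minimizers as trial functions and the bound on $\int w\varphi^2$ in Lemma \ref{lem:apos}. The potentials $V_s^\circ$ satisfy \eqref{eq:Ra}--\eqref{eq:Rc} with common constants. We claim that
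\begin{equation}\label{eq:cont}
\ao\big(\max\{V_s^\circ,V_{s_n}^\circ\}\big)\to1\qquad\text{whenever }s_n\to s .
\end{equation}
Given \eqref{eq:cont}, Lemma \ref{lem:close} shows that the equivalence class of $V_s^\circ$ is locally constant on $[0,\infty]$. It is therefore constant, which proves the theorem.

To prove \eqref{eq:cont}, let $\eta>0$. Choose $s^+\in[s,\infty]$ such that $s_n\le s^+$ for large $n$ and $\ao(V_{s^+})\le(1+\eta)\ao(V_s)$. Let $U$ be the dilation of $V_{s^+}$ by $1/\ao(V_s)$. Then $\ao(U)\le1+\eta$, $V_s^\circ\le U$, and $V_{s_n}^\circ\le U^{(\lambda_n)}$ with $\lambda_n\to1$.

Let $\varphi\ge0$ be the minimizer for $U$. We use $\min\{\varphi,\varphi(\cdot/\lambda_n)\}$ as a trial function for $\max\{U,U^{(\lambda_n)}\}$. Its kinetic and repulsive energy densities are each bounded by the larger of the corresponding densities for $U$ and $U^{(\lambda_n)}$. These maxima converge in $L^1$ to the densities for $U$, because dilations act continuously on $L^1$. The attractive part converges by dominated convergence. Hence
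$$\limsup_{n\to\infty}\ao\big(\max\{U,U^{(\lambda_n)}\}\big)\le\ao(U)\le1+\eta .$$
Since $\ao$ is monotone in the potential, \eqref{eq:cont} follows.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Proposition \ref{prop:sharp}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:apos}, $\ao>0$. Dilating a fixed bump function, we find a smooth, non-negative, radially decreasing and compactly supported $W$ with scattering length $\ao$. For such a potential, Dirichlet, Neumann and periodic boundary conditions give the same free energy density \cite{Robinson}.

By \cite[Theorem 1.1]{HHNST}, $f_W$ satisfies \eqref{eq:lower}, with $\nu$ in place of $\nu'$, for $0\le T\le\rho\ao(\rho\ao^3)^{-\nu}$. By \cite[Theorem 1]{HHST}, $f_W$ satisfies \eqref{eq:upper} for $0\le T\le C_0\rho\ao$. In both ranges $T^{5/4}\le C\rho$. Theorem \ref{thm:univ} with $\kappa=3/2+\nu'<(\sigma-1)/2$ gives $|f_V-f_W|\le C\rho^{5/2+\nu'}$, which completes the proof.
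\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
We use the cluster expansion for Ginibre's loop gas \cite{Ginibre,PU}, at activity $z=e^{\mu/T}$. Loops with winding number $j$ have weight at most $|z|^jj^{-5/2}(T/4\pi)^{3/2}$ per unit volume, and they repel each other. The Koteck\'y--Preiss criterion, with the function $j/2$, holds for $|z|\le1/2$ as soon as $\sqrt T\|V\|_1$ is small. So for small $T$ the pressures $p_V$ and $p_W$ are analytic in this disc and bounded by $CT^{5/2}$. Hence
$$p_V-p_W=\sum_{n\ge2}c_nz^n,\qquad|c_n|\le C2^nT^{5/2}.$$

The Beth--Uhlenbeck formula \cite{BU} expresses $c_2$ in terms of the phase shifts:
$$c_2=\frac4\pi\Big(\frac T{2\pi}\Big)^{3/2}\int_0^\infty ke^{-2k^2/T}\sum_{l\ {\rm even}}(2l+1)\big(\delta_l^V(k)-\delta_l^W(k)\big)\dd k .$$
Let $r_V$ and $r_W$ be the effective ranges. By the effective range expansion, the sum equals $-\frac12\ao^2(r_V-r_W)k^3+O(k^5)$. Thus $|c_2|\ge cT^4$ for small $T$.

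Let $z_1=T^{\eps/2}$ and $m=\lceil4/\eps\rceil$. On $[0,z_1]$ the terms with $n>m$ sum to $O(T^{9/2+\eps/2})$. All norms on the polynomials of degree $m$ are equivalent. Assuming, as we may, that $\eps<1$, we conclude that
$$\sup_{0\le z\le z_1}|p_V-p_W|\ge c|c_2|z_1^2-CT^{9/2+\eps/2}\ge cT^{4+\eps}.$$
For $z\le z_1$ the densities $T^{-1}z\partial_zp$ of both gases are at most $CT^{3/2}z_1\le T^{3/2}$. The pressure is the Legendre transform of the free energy. So the left-hand side is at most $\sup_{\rho\le T^{3/2}}|f_V-f_W|$.
\end{proof}

\end{document}
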